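\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,enumitem}
\setenumerate{noitemsep,topsep=2pt,parsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\imb}{\mathrm{imb}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Exact Stochastic Bipartite Matching\\ With Polylogarithmically Many Queries per Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In stochastic matching, each edge of a known graph exists independently with probability at least $p$, and an edge must be queried before it can be used. The known bounds on the number of queries per vertex that suffice for a $(1-\epsilon)$ fraction of the omniscient optimum are at least linear in $1/\epsilon$, even for adaptive algorithms on bipartite graphs.

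We improve this dependence exponentially. For every bipartite graph, we give an adaptive algorithm that obtains a $(1-\epsilon)$-approximation with $\polylog(1/\epsilon)/p^2$ queries per vertex, whatever the size of the graph. With $\polylog(n)/p^2$ queries per vertex, it finds an \emph{exact} maximum matching of the existing edges with high probability. Both results extend to weighted graphs, with a polylogarithmic dependence on the largest weight.

The bounds are optimal up to the power of the logarithm: for small $\epsilon$, every algorithm needs $\Omega(\log(1/\epsilon)/p^2)$ queries per vertex. We also show that no such improvement is possible for $3$-set packing. In kidney exchange with cycles and chains of unrestricted length, our result means that polylogarithmically many crossmatch tests per person yield as many transplants as testing everything.
\end{abstract}

\section{Introduction}

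An instance of \emph{stochastic matching} is a graph $G=(V,E)$ on $n$ vertices in which each edge $e$ exists with a known probability $p_e\geq p$, independently of the others. An algorithm queries some edges and outputs a matching among those that turn out to exist. It is compared with the \emph{omniscient optimum}, the best matching among all existing edges. The scarce resource is the number of queries at each vertex.

Blum et al.~\cite{BDH+} showed that a number of adaptive queries per vertex that does not depend on $n$ gives a $(1-\epsilon)$-approximation. Their bound is exponential in $1/\epsilon$, and they asked whether the dependence on $\epsilon$ and $p$ can be improved. Assadi, Khanna, and Li~\cite{AKL} reduced it to $O(\log(1/\epsilon p)/(\epsilon p))$, and the dependence on $1/\epsilon$ has remained at least linear since. An exact solution corresponds to $\epsilon<1/n$, where such a bound allows querying the whole graph. This leaves a basic question open: with few queries per vertex, must one give up anything at all?

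\subsection{Our results and techniques}

For bipartite graphs the answer is no. We prove the following.
\begin{enumerate}
\item With integer weights of at most $W$, an exact maximum-weight matching can be found with high probability using $\polylog(nW)/p^2$ queries per vertex (Corollary~\ref{cor:exact}).
\item With weights in $[1,W]$, a $(1-\epsilon)$-approximation takes $\polylog(W/\epsilon)/p^2$ queries per vertex, independently of $n$ (Corollary~\ref{cor:approx}).
\item For small $\epsilon$, even unweighted bipartite graphs require $\Omega(\log(1/\epsilon)/p^2)$ queries per vertex (Theorem~\ref{thm:lower}). So the cost of high accuracy scales with $1/p^2$, whereas the cost of any fixed accuracy scales with $1/p$.
\item For $3$-set packing, $\Omega(1/(\epsilon\log^2(1/\epsilon)))$ queries per element are necessary (Theorem~\ref{thm:sets}).
\end{enumerate}
The upper bounds hold at every vertex in every execution. They concern the number of queries only: we do not bound the running time or the number of rounds, and the power of the logarithm is large. We do not settle the case of non-bipartite graphs.

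The difficulty is that closing the last $\epsilon$ of the gap may require alternating paths of length $1/\epsilon$. A given long path almost never exists, and a method that loses a small fraction of the paths at each step loses nearly all of them. We therefore work with a \emph{circulation}, and keep it balanced as we query.

The circulation is the conditional expectation, given the answers so far, of the alternating paths and cycles that lead from our current matching to the optimum. We first query every edge that carries a noticeable share of the flow at \emph{both} of its endpoints. A supermartingale shows that each vertex is charged only a few times. Afterwards, every unqueried edge is one of many alternatives at its busier endpoint.

We then move the circulation onto edges that are known to exist, going from the least busy vertices to the busiest. A vertex samples a few of its edges. Sampling approximately preserves cuts, so balance can be restored by a slight rescaling. The vertex is then bypassed, by joining its incoming and outgoing flow into longer routes. However long a route becomes, only its first and last edges can be unqueried, and this is the source of the factor $1/p^2$. Rescaling could destroy the gain of the circulation, which may be tiny compared with the edge weights. We prevent this by first tilting the circulation in its most profitable direction.

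\subsection{Application to kidney exchange}

In kidney exchange, a query is a crossmatch test between a donor and a patient, and each person can take part in only a limited number of tests~\cite{BDH+}. When cycles and chains may have any length, clearing the exchange is a weighted bipartite matching problem~\cite{ABS}.

To see this, put the $n$ donors on one side and the patients on the other. A potential transplant is an edge of weight $n+1$. Each patient is joined to his or her own donor by an edge of weight $n$ that exists with certainty. Each altruistic donor brings a dummy patient, who is joined to all donors by such edges. A maximum-weight matching is perfect, because $(n-1)(n+1)<n^2$. It describes disjoint cycles and chains, and its weight is $n^2$ plus the number of transplants. By Corollary~\ref{cor:exact}, if crossmatches succeed independently, then $\polylog(n)/p^2$ tests per person give the largest possible number of transplants with high probability.

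\section{Related work}

We discuss work on the same model first, and then the sources of our tools.

\subsection{Stochastic matching}

Besides~\cite{BDH+,AKL}, adaptive algorithms were given by Maehara and Yamaguchi~\cite{MY} and by Behnezhad and Reyhani~\cite{BR}. Both handle weights. The bounds of the former are at least linear in $1/\epsilon$ and depend on the weights, and those of the latter are exponential in $1/\epsilon$. All four papers also treat non-bipartite graphs and bound the number of rounds. For $\epsilon\geq p$ and up to logarithmic factors, the bound of~\cite{AKL} is at least as good as ours.

Non-adaptive $(1-\epsilon)$-approximations were found by Behnezhad, Derakhshan, and Hajiaghayi~\cite{BDH20} and improved by Azarmehr et al.~\cite{ABGR}. Recently, Behnezhad~\cite{B26} showed that $\mathrm{poly}(1/\epsilon)/p$ non-adaptive queries per vertex suffice and that $\Omega(1/(\epsilon p))$ are needed. These works use the distinction, due to Behnezhad et al.~\cite{BFHR}, between edges that are likely and unlikely to be in the optimum. Algorithm~\ref{alg:spread} uses a relative version of it, updated after every answer.

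Exact solutions with few queries are known for minimum spanning trees~\cite{GV} and for \emph{maximal} matchings~\cite{ABV}. The closest result on maximum matchings comes from communication complexity. Blikstad et al.~\cite{BBEMN} find an exact maximum bipartite matching by a cutting-plane method that discovers $O(n\log n)$ edges. In our model this gives $O(n\log n/p)$ expected queries \emph{in total}, but it does not limit the queries at any one vertex. Theorem~\ref{thm:lower} shows that the two measures really differ.

\subsection{Sampling and connectivity}

Karger~\cite{Karger} showed that random sampling preserves the cuts of a well-connected graph. Goel, Kapralov, and Khanna~\cite{GKK} used this to preserve perfect matchings in regular bipartite graphs, and Azarmehr, Blum, and Vakilian~\cite{ABV} adapted their argument to stochastic maximal matching. Our sampling step builds on the same idea. We also borrow the charging of a sparse cut to its smaller side, familiar from expander decompositions, the disjointness of isolating cuts~\cite{LP}, and the vertex hashing of~\cite{AKL}.

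\section{The Model}

Let $G=(V,E)$ be bipartite with sides $L$ and $R$, and let $n=|V|$. Parallel edges are allowed. Each edge has a known weight $w_e\geq 0$ and exists independently with a known probability $p_e\geq p$. The random variable $\OPT$ is the maximum weight of a matching of existing edges. An algorithm may be randomized and may choose each query based on earlier answers. It must output a matching $M$ of edges that it has found to exist, and it is a \emph{$(1-\epsilon)$-approximation} if $\E[w(M)]\geq(1-\epsilon)\E[\OPT]$.

The \emph{history} consists of the algorithm's answers and coin tosses so far. Given the history, the unqueried edges still exist independently with their original probabilities. We write $z_+=\max\{z,0\}$.

The next example shows why a limit at every vertex is more demanding than a limit on the total.

\begin{example}\label{ex:hubs}
Take $t$ disjoint copies of $K_{t,t}$, called blocks, and choose vertices $a_i\in R$ and $b_i\in L$ in block $i$. Add a vertex $u\in L$ adjacent to every $a_i$ and a vertex $v\in R$ adjacent to every $b_i$. Every edge has probability $p$. Since the blocks are balanced, a perfect matching must use both $ua_i$ and $b_iv$ for some $i$.
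\end{example}

After the blocks have been matched, a breadth-first search for an augmenting path from $u$ queries all $t$ edges at $u$. This is negligible in total, but it puts about $\sqrt n$ queries on one vertex. It is better to treat the pair $ua_i,b_iv$ as a single connection from $u$ to $v$, which exists with probability $p^2$, and to sample a few such connections.

\section{Adaptive Algorithm}\label{sec:main}

Throughout Sections~\ref{sec:main} and~\ref{sec:round}, except in the two corollaries, weights lie in $[0,1]$. Our upper bounds follow from one additive guarantee.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1/2)$ there is an adaptive algorithm that, on any bipartite graph with weights in $[0,1]$, makes $O(\log^{35}(1/\delta)/p^2)$ queries per vertex and returns a matching $M$ with $\E[w(M)]\geq\E[\OPT]-\delta n$.
\end{theorem}

Let $\ell\geq20$ be the least integer with $100\ell^22^{-\ell}\leq\delta$, so $\ell=O(\log(1/\delta))$. Set
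\[
\eta=2^{-\ell},\qquad \kappa=\frac1{8\ell},\qquad \zeta=\frac1{40\ell},\qquad \Gamma=10^6\ell^4 .
\]
As $p$ is only a lower bound, we may decrease it by a factor of at most $\Gamma^2$ so that \emph{$p$ is an integer power of $\Gamma^{-2}$}. We do so, and then set $\tau=p^2/\Gamma^4$.

Let $M$ be a matching of edges known to exist. Call a vertex an \emph{entry} if it is in $L$ and unmatched or in $R$ and matched, and an \emph{exit} otherwise. The digraph $D(M)$ on $V$ has three kinds of arcs.
\begin{enumerate}
\item \emph{Edge arcs.} An edge $e\notin M$ is directed from $L$ to $R$ and has gain $w_e$. An edge $e\in M$ is directed from $R$ to $L$ and has gain $-w_e$.
\item \emph{Closing arcs} go from every exit to every entry and have gain $0$.
\item \emph{Repair arcs} join every ordered pair of distinct vertices and have gain $-2$.
\end{enumerate}
For a matching $M'$, each component of $M\triangle M'$ is a directed cycle or a directed path from an entry to an exit. We add a closing arc to each path, and thus regard all components as cycles. Repair arcs will let us pay for rare failures. For a circulation $f\geq0$ in $D(M)$, $\gain(f)$ is the sum of flow times gain over all arcs. The \emph{load} of a vertex is the total flow on the edge arcs incident to it.

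Algorithm~\ref{alg:main} improves $M$ in phases. In each phase it aims at a random family $\mathcal C$ of cycles. It does not know $\mathcal C$, but it knows its distribution given the history.

\begin{algorithm}[ht]
\caption{\textsc{Adaptive Algorithm for Stochastic Bipartite Matching}}\label{alg:main}
{\bf Input}: A bipartite graph with weights in $[0,1]$.\\
{\bf Notation}: $M^*$ is the (unknown) maximum-weight matching of existing edges, with ties broken by a fixed rule.
\begin{enumerate}
\item Set $M\gets\emptyset$.
\item Repeat $24\ell^2$ times:
\begin{enumerate}
\item Define $M'$ by numbering the edges of $M^*$ along each component of $M\triangle M^*$ as $1,2,\dots$, and deleting from $M^*$ those whose number is divisible by $2^\ell$. Let $\mathcal C_j$ be the family of components of $M\triangle M'$ with gain in $[2^j,2^{j+1})$.
\item Choose $j\in\{-\ell,\dots,\ell\}$ to maximize $\E[\gain(\mathcal C_j)\mid\text{history}]$, and let $\mathcal C=\mathcal C_j$.
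\item Run Algorithm~\ref{alg:spread}. Apply Lemma~\ref{lem:round} to each circulation it returns.
\item Let $M$ be a maximum-weight matching of the edges known to exist.
\end{enumerate}
\item Output $M$.
\end{enumerate}
\end{algorithm}

A circulation on known edges can be turned into a better matching. This is where we use bipartiteness.

\begin{lemma}\label{lem:extract}
Let $f$ be a circulation in $D(M)$ with all loads at most $4$, whose edge arcs are known to exist. Then the edges known to exist contain a matching of weight at least $w(M)+\gain(f)/4$.
\end{lemma}
\begin{proof}
Let $y=f/4$, and let $\rho$ be the total flow of $y$ on repair arcs. Put $x_e=y(e)$ for $e\notin M$ and $x_e=1-y(e)\geq0$ for $e\in M$. Then $\sum_ew_ex_e=w(M)+\gain(y)+2\rho$.

An unmatched vertex has $x$-degree at most $1$. A matched vertex of $L$ is entered only by its matching edge and by repair arcs, so its $x$-degree exceeds $1$ by at most the repair flow entering it. Likewise, the excess at a matched vertex of $R$ is at most the repair flow leaving it. Decreasing $x$ by a total of at most $2\rho$ therefore gives a fractional matching. The bipartite matching polytope is integral, and the lemma follows.
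\end{proof}

Call a circulation $f$ on a vertex set $P$ \emph{spread} if it uses no edge known to be absent and there are numbers $m_v\in[\eta,1]$, for $v\in P$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item every vertex $v$ has load at most $2m_v$;
\item every unqueried edge $uv$ carries flow at most $\tau\max\{m_u,m_v\}$;
\item whenever $u\in S\subset P$ and $v\in P\setminus S$, the flow leaving $S$ is at least $\kappa\min\{m_u,m_v\}$.
\end{enumerate}
Algorithm~\ref{alg:spread} produces spread circulations by removing violations of (S2) and (S3) one at a time.

\begin{algorithm}[ht]
\caption{\textsc{Finding Spread Circulations}}\label{alg:spread}
{\bf Input}: The matching $M$ and the definition of the random family $\mathcal C$.\\
{\bf Notation}: We keep a partition of $V$, initially $\{V\}$. A cycle of $\mathcal C$ is \emph{live} if it lies within one part. The following are recomputed after every step, with probabilities conditioned on the history:
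\[
x(a)=\Pr[\text{arc $a$ is on a live cycle}],\qquad m_v=\max\{\eta,\Pr[\text{$v$ is on a live cycle}]\}.
\]
Also, $Y_v$ is the sum of $x(e)$ over the unqueried edges $e$ at $v$. For a part $P$, the circulation $f_P$ is the restriction of $x$ to $P$, plus flow $\eta/|P|$ on every repair arc inside $P$.
\begin{enumerate}
\item While one of the following steps applies, perform it.
\begin{enumerate}
\item If a set $S$ violates (S3) for some $f_P$, split $P$ into $S$ and $P\setminus S$.
\item If an unqueried edge $e=uv$ has $x(e)>\tau\max\{m_u,m_v\}$ and $Y_u,Y_v\geq\eta$, query it.
\end{enumerate}
\item For every unqueried edge that has an endpoint $v$ with $Y_v<\eta$, move its flow to the parallel repair arc. Return the circulations $f_P$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:spread}
Algorithm~\ref{alg:spread} returns spread circulations of expected total gain at least $\frac12\E[\gain(\mathcal C)]-5\eta n$. Each vertex receives more than $\lceil2\ell/\tau\rceil$ queries with probability at most $\eta$.
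\end{lemma}
\begin{proof}
There are finitely many possible splits and queries, so the algorithm stops. Property (S1) holds because the cycles of $\mathcal C$ are simple and disjoint. Properties (S2) and (S3) follow from the stopping rule and Step~2.

Consider a split, with violating pair $u\in S$ and $v\notin S$. Since $f_P$ is a circulation, we may exchange the two sides and assume $|S|\leq|P|/2$. The repair arcs alone carry at least $\eta|S|/2$ out of $S$, so $\eta|S|/2<\kappa m_u$. Hence $|S|<2^\ell$ and $m_u>\eta$, and the latter means that $m_u$ is the probability that $u$ is on a live cycle. Every live cycle destroyed by the split has an arc leaving $S$, so the conditional expected number destroyed is less than $\kappa m_u$. The conditional expected number of live cycles inside $S$ is therefore at least $m_u/2$.

Thus each split destroys, in expectation, at most $2\kappa$ times as many cycles as it leaves in its smaller side. A cycle is in the smaller side at most $\ell$ times. In total, at most $2\kappa\ell\,\E|\mathcal C|=\frac14\E|\mathcal C|$ cycles are destroyed in expectation. The gains in $\mathcal C$ lie in a fixed interval $[2^j,2^{j+1})$, so the final $x$ has $\E[\gain(x)]\geq\frac12\E[\gain(\mathcal C)]$. The added repair flow costs at most $2\eta n$, and Step~2 costs at most $3\eta n$.

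Now fix $v$. Unqueried edges are not in $M$, so a cycle has at most one of them at $v$. Hence $Y_v$ is the conditional probability that $v$ has an unqueried edge on a live cycle, and $Y_v\leq m_v$. A split cannot increase $Y_v$, and a query elsewhere preserves it in expectation. A query of an edge $e$ at $v$ changes it, in expectation, to $Y_v-x(e)\leq(1-\tau)Y_v$. So if $Q_v$ counts the queries made at $v$ so far, $(1-\tau)^{-Q_v}Y_v$ is a nonnegative supermartingale that starts at most at $1$. Query number $q+1$ requires it to reach $(1-\tau)^{-q}\eta$. By the maximal inequality, this has probability at most $(1-\tau)^q/\eta$, which is at most $\eta$ for $q\geq2\ell/\tau$.
\end{proof}

The main technical statement, proved in Section~\ref{sec:round}, is that a spread circulation can be moved onto existing edges at almost no loss.

\begin{lemma}\label{lem:round}
Given a spread circulation $f$ on $P$, one can query edges inside $P$ and obtain a circulation $f'$ on $P$, with loads at most $4$ and with all edge arcs known to exist, such that $\E[\gain(f')]\geq\gain(f)-\eta|P|$. Each vertex receives more than $40\ell\Gamma^3/p^2$ queries with probability at most $\eta$.
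\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on the history at the start of a phase, and let $\Phi=\E[\OPT]-w(M)$. We have $w(M')\geq w(M^*)-\eta n$. Each component of $M\triangle M'$ has fewer than $2^{\ell+1}$ edges of $M'$, and hence gain less than $2^{\ell+1}$. The components with gain less than $\eta$ contribute at most $\eta n$. Therefore
\[
\E[\gain(\mathcal C)]\geq\frac{\Phi-2\eta n}{2\ell+1}\geq\frac{\Phi}{3\ell}-\eta n .
\]
Apply Lemmas~\ref{lem:spread} and~\ref{lem:round}, and then Lemma~\ref{lem:extract} to the sum of the resulting circulations, which lie on disjoint parts. The expected increase of $w(M)$ is at least
\[
\frac14\Big(\frac{\Phi}{6\ell}-7\eta n\Big)\geq\frac{\Phi}{24\ell}-2\eta n.
\]
After $24\ell^2$ phases, $\E[\OPT-w(M)]\leq e^{-\ell}n+48\ell\eta n\leq49\ell\eta n$.

Let $B=24\ell^2(\lceil2\ell/\tau\rceil+\lceil40\ell\Gamma^3/p^2\rceil)$. Each vertex receives more than $B$ queries with probability at most $48\ell^2\eta$. To make $B$ a strict limit, whenever Algorithm~\ref{alg:main} asks about an edge $e$ at a vertex where it has already asked $B$ times, we answer with a coin of bias $p_e$ instead of a query. This does not change the distribution of its execution. At the end we remove these edges from $M$, losing at most one edge for each vertex that exceeded the limit. The total expected loss is at most $(49\ell+48\ell^2)\eta n\leq\delta n$. In terms of the original value of $p$, we have $B=O(\ell^3\Gamma^8/p^2)=O(\ell^{35}/p^2)$.
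\end{proof}

\begin{corollary}\label{cor:exact}
On bipartite graphs with integer weights in $[0,W]$, $\polylog(nW)/p^2$ queries per vertex suffice to find a matching of weight exactly $\OPT$ with probability at least $1-1/n$.
\end{corollary}
\begin{proof}
Divide the weights by $W$ and take $\delta=1/(n^2W)$. In the original units, $\OPT-w(M)$ is a nonnegative integer with expectation at most $1/n$.
\end{proof}

\begin{corollary}\label{cor:approx}
On bipartite graphs with weights in $[1,W]$, and for $\epsilon\leq1/2$, there is a $(1-\epsilon)$-approximation with $\polylog(W/\epsilon)/p^2$ queries per vertex.
\end{corollary}
\begin{proof}
If $\sum_ep_e\leq1$, there are at most $1/p$ edges and we query them all. Otherwise, let $\mu$ be the maximum cardinality of a matching of existing edges, and let $\bar\mu=\E[\mu]$. Then $1/2\leq\bar\mu\leq\E[\OPT]$. Deleting an edge lowers $\mu$ by at most $1$, and at most $\mu$ edges have this effect. So the Efron--Stein inequality gives $\E[\mu^2]\leq\bar\mu^2+\bar\mu\leq3\bar\mu^2$.

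Assign the vertices on each side independently and uniformly to $t=\lceil6W\bar\mu/\epsilon\rceil\leq7W\bar\mu/\epsilon$ classes, and merge each class into one vertex, keeping parallel edges. Matchings and query limits in the new graph carry over to $G$. In expectation, at most $\E[\mu^2]/t$ pairs of edges of an optimal matching become adjacent. Hence the expected optimum falls by at most $3W\bar\mu^2/t\leq\epsilon\bar\mu/2$. Now apply Theorem~\ref{thm:main}, with the weights divided by $W$ and $\delta=\epsilon^2/(28W^2)$. This loses at most a further $2t\delta W\leq\epsilon\bar\mu/2$.
\end{proof}

\section{Rounding a Spread Circulation}\label{sec:round}

In this section we prove Lemma~\ref{lem:round}. We use two classical theorems. They are usually stated for multigraphs, and extend to real weights by scaling and compactness.

\begin{lemma}[Nash-Williams~\cite{NW}, Tutte~\cite{Tutte}]\label{lem:trees}
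If every cut of a weighted undirected graph has weight at least $2\lambda$, then there is a random spanning tree $T$ such that each edge has weight at least $\lambda$ times its probability of being in $T$.
\end{lemma}

\begin{lemma}[Frank~\cite{Frank}, Jackson~\cite{Jackson}]\label{lem:split}
Let $z$ be a vertex of a circulation. The flow entering $z$ from other vertices can be paired with the flow leaving $z$ for other vertices so that the following holds. If each paired amount on arcs $az$ and $zb$ is moved to a new arc $ab$, then for all $u,v\neq z$ the minimum flow leaving a set that contains $u$ but not $v$ is unchanged.
\end{lemma}

\subsection{The procedure}

Let $k=|P|$. The \emph{scale} $s(v)$ of a vertex is the largest power of $\Gamma^{-2}$ that is at most $m_v$. Thus $s(v)\leq m_v<\Gamma^2s(v)$, and there are at most $\ell$ possible scales. The scale of an edge is $s(uv)=\max\{s(u),s(v)\}$. We process the scales $\xi$ in increasing order. At scale $\xi$, the \emph{active} vertices are those in $N=\{v\in P:s(v)\geq\xi\}$.

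A \emph{route} is a walk in $D(M)$ inside $P$ whose two ends are active, and possibly equal, and whose other vertices are distinct and inactive. We also count a simple cycle of inactive vertices as a route, with no ends. For a vector $y$ indexed by routes, $y(e)$ is its total on the routes through edge $e$. Loads and gain are defined by adding up along the routes. For $S\subseteq N$, let $y^+(S)$ be the total on routes from $S$ to $N\setminus S$, and put
\[
y(\partial S)=y^+(S)+y^+(N\setminus S),\qquad
\imb(y)=\frac12\sum_{v\in N}\big|y^+(\{v\})-y^+(N\setminus\{v\})\big| .
\]
The \emph{imbalance} $\imb$ is a seminorm. Adding repair arcs with total flow $\imb(y)$ makes $y$ balanced, and the resulting gain is $\val(y)=\gain(y)-2\,\imb(y)$.

A \emph{$(\xi,\sigma)$-plan} is a vector $f\geq0$ on routes that has $\imb(f)=0$, uses no edge known to be absent, and satisfies:
\begin{enumerate}[label=(P\arabic*)]
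\item every $v\in P$ has load at most $2\sigma\max\{m_v,\min\{\xi,1\}\}$;
\item every unqueried edge has $f(e)\leq\sigma p^2s(e)/\Gamma^2$, and has $f(e)=0$ if $s(e)<\xi$;
\item $f^+(S)\geq(\kappa/\sigma)\min\{s(u),s(v)\}$ whenever $u\in S\subset N$ and $v\in N\setminus S$.
\end{enumerate}
A spread circulation, with each arc as a route, is a plan for the smallest scale with $\sigma=1$. By (P2), every unqueried edge in use has an active endpoint. So \emph{a route of a plan has at most two unqueried edges}.

Algorithm~\ref{alg:scale} processes one scale. Only routes with $f(r)>0$ take part in it. Put $\nu=\xi/\Gamma$. A route is \emph{due} if it contains an unqueried edge of scale $\xi$, and we fix one such edge as its \emph{primary} edge. If a due route has another unqueried edge, of scale at most $\xi/p$, that edge is its \emph{secondary} edge. The \emph{prize} of a due route is $\nu$ if it has a secondary edge, and $p\nu$ otherwise. These notions are fixed at the start of the scale. To \emph{test} an edge $e$, we query it, and if it exists we declare success with probability $p/p_e$. A test of an unqueried edge succeeds with probability exactly $p$.

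\begin{algorithm}[ht]
\caption{\textsc{Eliminating One Scale}}\label{alg:scale}
{\bf Input}: A $(\xi,\sigma)$-plan $f$ with $\xi\leq1$ and $1\leq\sigma\leq2$. Let $\sigma'=\sigma/(1-15\zeta)$.
\begin{enumerate}
\item \emph{Tilt.} Let $h^*$ maximize $\val(h)$ subject to $|h|\leq5\zeta f$ coordinatewise. Put $g=f+h^*$.
\item \emph{Sample.} Set $X\gets g$. Give the due routes a turn each, in a fixed order. On the turn of $r$, unless $r$ has been cancelled:
\begin{enumerate}
\item With probability $g(r)/(p^2\nu)$, test its primary edge. If the test succeeds, test its secondary edge, if it has one.
\item If $r$ was tested and all its tests succeeded, set $X(r)$ to its prize. Otherwise set $X(r)\gets0$.
\item \emph{Cancel} every other route $r'$ through an edge just queried, setting $X(r')\gets0$.
\end{enumerate}
\item \emph{Rebalance.} Let $Z$ minimize $\imb(Z-g)$ subject to $|Z-X|\leq3\zeta X$. Obtain $F$ by adding to $Z$ repair arcs of total flow $\imb(Z)$ that balance it.
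\item \emph{Reconnect.} For each scale $\xi'>\xi$, let $N'=\{v:s(v)\geq\xi'\}$ and $\rho=2(1-5\zeta)\kappa\xi'/\sigma$. Call $S\subset N$ \emph{weak} if both $S$ and $N\setminus S$ meet $N'$ and $X(\partial S)<(1-7\zeta)\rho$. Choose a minimal set $U\subseteq N'$ that meets all weak sets. Add to $F$ a cycle of repair arcs through $U$ with flow $\rho/2$.
\item \emph{Trim.} Wherever a load or an unqueried edge exceeds its bound in (P1) or (P2), taken with parameters $(\xi,\sigma')$, move the excess from edge arcs to the parallel repair arcs. This replaces part of a route's flow by flow on a route with the same vertices.
\item \emph{Bypass.} Apply Lemma~\ref{lem:split} to each vertex of scale $\xi$ in turn, viewing routes as arcs and concatenating paired routes. The vertex becomes inactive. If a walk now repeats an inactive vertex, detach the closed subwalk and keep it as separate cycles. Return $F$.
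\end{enumerate}
\end{algorithm}

\subsection{Analysis of the sampling step}

For a function $\alpha$ on routes, write $y(\alpha)=\sum_r\alpha(r)y(r)$. Expectations are conditioned on the history at the start of the scale.

\begin{lemma}\label{lem:moments}
The vector $X$ at the end of Step~2 has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $(1-\zeta)g\leq\E[X]\leq g$.
\item If $0\leq\alpha\leq1$ and $\theta=\zeta/(4\nu)$, then $\E\big[e^{\pm\theta(X(\alpha)-g(\alpha))}\big]\leq e^{\theta\zeta g(\alpha)}$.
\item Suppose $\alpha\geq0$, $f(\alpha)\leq b$, and $\alpha(r)$ times the prize of $r$ is at most $b/\Gamma$ for every due route $r$. Then $\E[(X(\alpha)-(1+8\zeta)b)_+]\leq(1+\zeta)g(\alpha)e^{-2\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (P2), an unqueried edge has $g(e)\leq3p^2s(e)/\Gamma^2$. So
\begin{equation}\label{eq:small}
g(e)\leq3p^2\nu/\Gamma\ \text{ for primary edges},\qquad g(e)\leq3p\nu/\Gamma\ \text{ for secondary edges}.
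\end{equation}
In particular, the probability in Step~2(a) is at most $1$. Let $\pi(r,e)$ be $g(r)/(p^2\nu)$ if $e$ is primary for $r$, let it be $g(r)/(p\nu)$ if $e$ is secondary for $r$, and let it be $0$ otherwise. Given the past, $e$ is queried on the turn of $r$ with probability at most $\pi(r,e)$. By~\eqref{eq:small}, $\sum_r\pi(r,e)\leq6/\Gamma$ for every $e$.

If $r$ has not been cancelled before its turn, the edges it tests are still unqueried, and so the new value of $X(r)$ has conditional mean $g(r)$. A route that wins its prize is never cancelled, since it has no further edge that can be queried at this scale. Any route is cancelled with probability at most $12/\Gamma\leq\zeta$. This proves (a).

For (b), write the change in $X(\alpha)$ on the turn of $r$ as $A_r-K_r$, where $A_r$ comes from $r$ itself and $K_r\geq0$ from cancellations. Given the past, $A_r$ has mean $0$, absolute value at most $\nu$, and second moment at most $\nu\alpha(r)g(r)$. By~\eqref{eq:small}, $K_r\leq\nu$. The conditional mean of $K_r$ is at most
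\[
\mu_r=\sum_e\pi(r,e)\sum_{r'\ni e}\alpha(r')g(r'),\qquad\text{and}\qquad\sum_r\mu_r\leq\frac{12}{\Gamma}g(\alpha).
\]
Using $e^z\leq1+z+z^2$ for $|z|\leq1$, we get
\[
\E\big[e^{\pm\theta(A_r-K_r)}\mid\text{past}\big]\leq\exp\big(\theta\mu_r+2\nu\theta^2(\alpha(r)g(r)+\mu_r)\big).
\]
These exponents are deterministic, and their sum is at most $\theta g(\alpha)\big(\frac{12}\Gamma+\frac\zeta2(1+\frac{12}\Gamma)\big)\leq\theta\zeta g(\alpha)$.

For (c), let $\beta=\zeta\Gamma/b$. A route that is not due contributes at most $\alpha(r)g(r)$ to $X(\alpha)$. A due route contributes a value in $[0,b/\Gamma]$, with conditional mean at most $\alpha(r)g(r)$. Since $e^z\leq1+(1+\zeta)z$ on $[0,\zeta]$, we have $\E[e^{\beta X(\alpha)}]\leq e^{\beta a}$, where $a=(1+\zeta)g(\alpha)\leq(1+7\zeta)b$. For $z,b'\geq0$ we have $(z-b')_+\leq e^{-\beta b'}(e^{\beta z}-1)/\beta$. With $b'=(1+8\zeta)b$, this gives
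\[
\E[(X(\alpha)-b')_+]\leq e^{-\beta b'}\,\frac{e^{\beta a}-1}{\beta}\leq a\,e^{-\beta(b'-a)}\leq a\,e^{-\zeta^2\Gamma}\leq a\,e^{-2\ell}.\qedhere
\]
\end{proof}

Because $\ell$ may be much smaller than $\log n$, we cannot expect every cut to be preserved. Instead we bound the worst additive error,
\[
\Delta=\max_{S\subseteq N}\Big(\big|X^+(S)-g^+(S)\big|-2\zeta g^+(S)\Big)\ \geq\ 0 .
\]
By definition, every $S\subseteq N$ satisfies
\begin{equation}\label{eq:cuts}
|X(\partial S)-g(\partial S)|\leq2\zeta g(\partial S)+2\Delta .
\end{equation}

\begin{lemma}\label{lem:cuts}
$\E[\Delta]\leq ke^{-2\ell}$.
\end{lemma}
\begin{proof}
We may assume $|N|\geq2$. View the routes as undirected edges on $N$, weighted by $f$. By (P3), every cut has weight at least $\kappa\xi$. Let $T$ be the random tree of Lemma~\ref{lem:trees}, and let $c_T(S)$ be the number of its edges that cross $S$. Then
\[
g^+(S)\geq\tfrac12f^+(S)=\tfrac14f(\partial S)\geq\tfrac18\kappa\xi\,\E_T[c_T(S)] .
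\]
Take $\theta=\zeta/(4\nu)$, so that $\theta\zeta\kappa\xi/8=\zeta^2\kappa\Gamma/32\geq2\ell$. By Lemma~\ref{lem:moments}(b) and Jensen's inequality,
\[
\E[e^{\theta\Delta}]\leq1+2\sum_{S\neq\emptyset,N}e^{-\theta\zeta g^+(S)}\leq1+2\,\E_T\sum_{S\neq\emptyset,N}e^{-2\ell c_T(S)} .
\]
Each set of tree edges is the cut of exactly two sets $S$. Hence, with $z=(1+e^{-2\ell})^{|N|-1}$, the right side equals $1+4(z-1)\leq z^4$. Taking logarithms and using Jensen's inequality again, $\E[\Delta]\leq4ke^{-2\ell}/\theta\leq ke^{-2\ell}$.
\end{proof}

\subsection{Restoring the plan}

\begin{lemma}\label{lem:scale}
Algorithm~\ref{alg:scale} returns a $(\Gamma^2\xi,\sigma')$-plan $F$ with $\E[\gain(F)]\geq\gain(f)-500\ell^2ke^{-2\ell}$.
\end{lemma}
\begin{proof}
We go through Steps 3 to 6.

\emph{Rebalancing.} Each route $r$ can be adjusted by $3\zeta X(r)$ in either direction. By the max-flow min-cut theorem, the least achievable $\imb(Z-g)$ is the maximum, over $S\subseteq N$, of the net flow of $X-g$ out of $S$ minus $3\zeta X(\partial S)$. The net flow is at most $2\zeta g(\partial S)+2\Delta$. By~\eqref{eq:cuts}, $3\zeta X(\partial S)\geq2\zeta g(\partial S)-\Delta$. Hence
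\begin{equation}\label{eq:imb}
\imb(Z-g)\leq3\Delta .
\end{equation}

Let $d=\E[Z]-g$ be the bias that sampling and rebalancing introduce. By Lemma~\ref{lem:moments}(a), $|d|\leq4\zeta g\leq5\zeta f$. By~\eqref{eq:imb} and convexity, $\imb(d)\leq3\E[\Delta]$. So $-d$ was a feasible choice in Step~1, and
\[
\val(h^*)\geq\val(-d)\geq-\gain(d)-6\E[\Delta].
\]
In other words, the tilt has already gained whatever the bias can lose. Since $f$ is balanced, $\imb(Z)\leq\imb(h^*)+3\Delta$. After Step~3, therefore,
\[
\E[\gain(F)]=\E[\val(Z)]\geq\gain(f)+\val(h^*)+\gain(d)-6\E[\Delta]\geq\gain(f)-12\E[\Delta].
\]

\emph{Reconnecting.} Fix a scale $\xi'>\xi$ and a set $S$ such that both $S$ and $N\setminus S$ meet $N'$. If $S$ is weak, so is its complement. Then $U$ meets both, and the added cycle gives $F^+(S)\geq\rho/2$. If $S$ is not weak, then
\[
F^+(S)=\tfrac12F(\partial S)\geq\tfrac12(1-3\zeta)(1-7\zeta)\rho .
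\]
In both cases $F^+(S)\geq\kappa\xi'/\sigma'$, which is (P3) for the vertices that remain active.

To bound the cost, suppose that there is a weak set, so that $|U|\geq2$. By minimality of $U$, each $u\in U$ lies in a weak set that contains no other vertex of $U$. Among all sets $S$ with $S\cap U=\{u\}$, let $S_u$ minimize $X(\partial S)$ and, subject to this, be as small as possible. Each $S_u$ is weak. The sets $S_u$ are disjoint, because
\[
X(\partial(S_u\setminus S_v))+X(\partial(S_v\setminus S_u))\leq X(\partial S_u)+X(\partial S_v)
\]
shows that $S_u\setminus S_v$ is also a minimizer for $u$.

Let $S^*$ be the union of all the $S_u$, and let $S'$ be a random union that includes each $S_u$ independently with probability $1/2$. Checking one route at a time, every vector $y$ satisfies
\[
\sum_uy(\partial S_u)=4\,\E_{S'}[y(\partial S')]-y(\partial S^*).
\]
Write $\Sigma=\sum_ug(\partial S_u)$, and note that $g(\partial S^*)\leq\Sigma$. Applying the identity to $g-X$ and to $g$, and using~\eqref{eq:cuts},
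\[
\sum_u(g-X)(\partial S_u)\leq2\zeta\big(4\,\E_{S'}[g(\partial S')]+g(\partial S^*)\big)+10\Delta\leq6\zeta\Sigma+10\Delta .
\]
By (P3), $g(\partial S_u)\geq\rho$. Since each $S_u$ is weak, the left side is at least $7\zeta\Sigma$. Hence $|U|\rho\leq\Sigma\leq10\Delta/\zeta$. The added cycle costs $|U|\rho$, so over all scales Step~4 costs at most $10\ell\Delta/\zeta=400\ell^2\Delta$.

\emph{Trimming.} Routes with $X(r)>0$ contain no edge known to be absent. Let $e$ be an edge that is still unqueried. If $s(e)\leq\xi/p$, then no route through $e$ has won a prize, so $Z(e)\leq(1+3\zeta)(1+5\zeta)f(e)$ and there is no excess. If $s(e)=\xi$, then moreover every route through $e$ is due, so $Z(e)=0$, as (P2) requires at the next scale.

If $s(e)>\xi/p$, then $s(e)\geq\Gamma^2\xi/p$, because $p$ is a power of $\Gamma^{-2}$. Its bound $b$ in (P2) is then at least $p\xi$. A due route through $e$ has no secondary edge, so its prize is $p\nu\leq b/\Gamma$. Thus Lemma~\ref{lem:moments}(c) applies, with $\alpha$ the indicator of the routes through $e$. It also applies to each vertex $v$, with $\alpha(r)\leq2$ the number of edge arcs of $r$ at $v$, and with $b\geq2\xi$ the bound in (P1).

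In both cases the new bound $b/(1-15\zeta)$ is at least $(1+3\zeta)(1+8\zeta)b$. So the expected excess is at most $2g(\alpha)e^{-2\ell}$. All loads of $g$ are at most $5$, so the values $g(\alpha)$ sum to at most $5k$ over vertices and $3k$ over edges. Moving a unit of flow to a repair arc costs at most $3$. Hence Step~5 has expected cost at most $48ke^{-2\ell}$, and it changes no cut.

\emph{Bypassing.} Step~6 does not change the total flow on any arc of $D(M)$. It therefore preserves the gain, (P1), and (P2), and it preserves (P3) by Lemma~\ref{lem:split}.

By Lemma~\ref{lem:cuts}, the total expected cost is at most $(12+400\ell^2+48)ke^{-2\ell}\leq500\ell^2ke^{-2\ell}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Run Algorithm~\ref{alg:scale} on each scale, from the smallest up to $1$. Throughout, $\sigma\leq(1-15\zeta)^{-\ell}\leq2$. The result is a plan with $\xi=\Gamma^2$. It is a circulation with loads at most $4$ by (P1), and it uses no unqueried edge by (P2). The expected loss is at most $500\ell^3ke^{-2\ell}\leq\eta k$.

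It remains to count the queries at a vertex $v$, whether or not it is active. Consider scale $\xi$. If $v$ is incident to a primary edge, then $s(v)\leq\xi$, and by (P1) its load under $g$ is at most $5\Gamma^2\xi$. If $v$ is incident to a secondary edge, then $s(v)\leq\xi/p$, and its load is at most $5\Gamma^2\xi/p$. So, in the notation of the proof of Lemma~\ref{lem:moments},
\[
\sum_{e\ni v}\sum_r\pi(r,e)\leq\frac{5\Gamma^2\xi}{p^2\nu}+\frac{5\Gamma^2\xi/p}{p\nu}=\frac{10\Gamma^3}{p^2}.
\]
Over all turns of all scales, the conditional expected numbers of queries at $v$ thus sum to at most $q=10\ell\Gamma^3/p^2$. Each turn makes at most two queries, so the total number $Q$ satisfies $\E[e^{Q/2}]\leq e^{(e-1)q/2}\leq e^q$. Hence $\Pr[Q>4q]\leq e^{-q}\leq\eta$.
\end{proof}

\section{Lower Bound}

Example~\ref{ex:hubs} shows that both the factor $1/p^2$ and a logarithmic factor are necessary.

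\begin{theorem}\label{thm:lower}
There is a constant $\epsilon_0>0$ such that the following holds for $p\leq1/2$ and $\epsilon\leq\min\{\epsilon_0,p^{16}\}$. There is an unweighted bipartite graph on $n=\Theta(\epsilon^{-1/2})$ vertices, with all probabilities equal to $p$, on which every $(1-\epsilon)$-approximation needs at least $\ln(1/\epsilon)/(7p^2)$ queries per vertex. The same bound holds for finding a maximum matching with probability $1-1/n$.
\end{theorem}
\begin{proof}
Take Example~\ref{ex:hubs} with $t=\lceil\epsilon^{-1/4}\rceil$. By Hall's theorem, a subgraph of $K_{s,s}$ with no perfect matching has two nonempty vertex sets on opposite sides, of total size $s+1$, with no edge between them. A union bound over the size $j$ of the smaller set shows that this has probability at most
\[
\min\Big\{1,\ 2\sum_{j\geq1}(s^2e^{-ps/2})^j\Big\}\leq4s^2e^{-ps/2}.
\]
Apply this to every block, both with and without its vertices $a_i$ and $b_i$. The whole graph then lacks a perfect matching with probability at most $e^{-p^2t}+8t^3e^{-p(t-1)/2}$. As $p^2t\geq\epsilon^{-1/8}$, this is at most $\sqrt\epsilon$ when $\epsilon_0$ is small.

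An algorithm with $B$ queries per vertex examines at most $2B$ of the pairs $\{ua_i,b_iv\}$. Each newly examined pair has both edges present with probability $p^2$. So with probability at least $(1-p^2)^{2B}\geq e^{-3Bp^2}$, the algorithm finds no such pair, and hence no perfect matching. Its output is therefore suboptimal with probability at least $e^{-3Bp^2}-\sqrt\epsilon$.

For a $(1-\epsilon)$-approximation, this probability is at most $\epsilon(t^2+1)\leq5\sqrt\epsilon$. For an exact algorithm, it is at most $1/n\leq5\sqrt\epsilon$. Thus $e^{-3Bp^2}\leq6\sqrt\epsilon$, which gives the bound.
\end{proof}

\section{No Generalization to $k$-Set Packing}

In stochastic $k$-set packing~\cite{BDH+}, sets of at most $k$ elements exist independently, and the goal is a largest disjoint collection of existing sets. Our algorithm relies on the fact that a route never needs more than two untested edges at once. Already for $k=3$, an improvement may need many untested sets at once.

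\begin{theorem}\label{thm:sets}
For $k=3$ and probabilities in $\{1/2,1\}$, every adaptive $(1-\epsilon)$-approximation needs $\Omega(1/(\epsilon\log^2(1/\epsilon)))$ queries per element.
\end{theorem}
\begin{proof}
Let $r$ be the largest integer with $r2^r+1\leq1/(10\epsilon)$, and assume that $\epsilon$ is small enough that $r\geq3$. Take shared elements $h_1,\dots,h_r$ and $2^r$ gadgets. Each gadget has its own elements $a_j,b_j,c_j$ for $j=1,\dots,r$, with indices modulo $r$. Its sets are the \emph{on} sets $\{a_j,b_j,h_j\}$, the \emph{off} sets $\{a_{j+1},b_j,c_j\}$, and the set $\{c_1,c_2,c_3\}$. On sets exist with probability $1/2$, and the others with probability $1$.

The off sets alone give $r$ disjoint sets in each gadget. To get $r+1$, a gadget must use $\{c_1,c_2,c_3\}$ together with $r$ on or off sets. These must be all on or all off, and so all on. At most one gadget can do this. Hence
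\[
\E[\OPT]=r2^r+1-(1-2^{-r})^{2^r}\geq r2^r+0.6 .
\]
An algorithm with $B$ queries per element examines on sets in at most $rB$ gadgets, so its expected value is at most $r2^r+rB2^{-r}$. A $(1-\epsilon)$-approximation loses at most $0.1$, so $B\geq2^r/(2r)$.
\end{proof}

\section{Conclusions \& future research}

In bipartite graphs, the number of adaptive queries per vertex needed for a $(1-\epsilon)$-approximation is $\log^{\Theta(1)}(1/\epsilon)/p^2$ once $\epsilon$ is small, and a polylogarithmic budget recovers the omniscient optimum exactly. For sets of size three, the cost remains nearly linear in $1/\epsilon$ at best.

\subsection{Open theoretical problems}

The first problem is whether the same per-vertex bound holds in non-bipartite graphs, which model pairwise kidney exchange. Our rounding restores vertex degrees but preserves cuts only approximately, and this is not enough for tight odd-set constraints.

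The second concerns rounds. Algorithm~\ref{alg:spread} asks one question at a time, and we do not know how few rounds suffice when each vertex has a polylogarithmic budget.

The third is to close the gap between the powers $35$ and $1$ of the logarithm, preferably with an algorithm that is also computationally efficient.

\begin{thebibliography}{99}\small
\bibitem{ABS} D.~J. Abraham, A.~Blum, and T.~Sandholm. Clearing algorithms for barter exchange markets: Enabling nationwide kidney exchanges. In \emph{EC}, 2007.
\bibitem{AKL} S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem with (very) few queries. In \emph{EC}, 2016.
\bibitem{ABGR} A.~Azarmehr, S.~Behnezhad, A.~Ghafari, and R.~Rubinfeld. Stochastic matching via in-n-out local computation algorithms. In \emph{STOC}, 2025.
\bibitem{ABV} A.~Azarmehr, A.~Blum, and A.~Vakilian. Stochastic matchings and maximality. arXiv:2612.09257, 2026.
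\bibitem{B26} S.~Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
\bibitem{BDH20} S.~Behnezhad, M.~Derakhshan, and M.~Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. In \emph{STOC}, 2020.
\bibitem{BFHR} S.~Behnezhad, A.~Farhadi, M.~Hajiaghayi, and N.~Reyhani. Stochastic matching with few queries: New algorithms and tools. In \emph{SODA}, 2019.
\bibitem{BR} S.~Behnezhad and N.~Reyhani. Almost optimal stochastic weighted matching with few queries. In \emph{EC}, 2018.
\bibitem{BBEMN} J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay, and D.~Nanongkai. Nearly optimal communication and query complexity of bipartite matching. In \emph{FOCS}, 2022.
\bibitem{BDH+} A.~Blum, J.~P. Dickerson, N.~Haghtalab, A.~D. Procaccia, T.~Sandholm, and A.~Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. In \emph{EC}, 2015. arXiv:1407.4094.
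\bibitem{Frank} A.~Frank. On connectivity properties of Eulerian digraphs. \emph{Annals of Discrete Mathematics}, 41, 1989.
\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna. Perfect matchings via uniform sampling in regular bipartite graphs. \emph{ACM Transactions on Algorithms}, 6(2), 2010.
\bibitem{GV} M.~X. Goemans and J.~Vondr\'ak. Covering minimum spanning trees of random subgraphs. \emph{Random Structures \& Algorithms}, 29(3), 2006.
\bibitem{Jackson} B.~Jackson. Some remarks on arc-connectivity, vertex splitting, and orientation in graphs and digraphs. \emph{Journal of Graph Theory}, 12(3), 1988.
\bibitem{Karger} D.~R. Karger. Random sampling in cut, flow, and network design problems. \emph{Mathematics of Operations Research}, 24(2), 1999.
\bibitem{LP} J.~Li and D.~Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. In \emph{FOCS}, 2020.
\bibitem{MY} T.~Maehara and Y.~Yamaguchi. Stochastic packing integer programs with few queries. In \emph{SODA}, 2018. arXiv:1707.04020.
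\bibitem{NW} C.~St.~J.~A. Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{Journal of the London Mathematical Society}, 36, 1961.
\bibitem{Tutte} W.~T. Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{Journal of the London Mathematical Society}, 36, 1961.
\end{thebibliography}

\end{document}
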